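\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\G}{\ensuremath{\mathrm{G}_2}}
\newcommand{\ph}{\varphi}
\newcommand{\ps}{\psi}
\newcommand{\hook}{\mathbin{\lrcorner}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\llangle}{\langle\!\langle}
\newcommand{\rrangle}{\rangle\!\rangle}
\renewcommand{\Re}{\operatorname{Re}}
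\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Non-trivial compact solitons for the Laplacian coflow \\ of $\G$-structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A soliton of the Laplacian coflow is a coclosed $\G$-structure whose $4$-form satisfies $\Delta\ps=\lambda\ps+\Lie_X\ps$. It is called trivial if $\ps$ is an eigenform of its Laplacian. We show that non-trivial solitons exist on compact manifolds, by two different constructions. The first gives an explicit soliton on the unit tangent bundle of every closed oriented hyperbolic $4$-manifold. Its vector field is a multiple of the generator of the geodesic flow, and it is \emph{not} a gradient soliton. The second is a bifurcation argument. It gives non-trivial solitons of positive Ricci curvature on infinitely many \emph{simply connected} closed $7$-manifolds. We also show that each of the $28$ oriented homotopy $7$-spheres carries a continuum of trivial solitons that are not nearly parallel.
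\end{abstract}

\tableofcontents

\section{Introduction}

The Laplacian flow $\partial_t\ph=\Delta\ph$ of $\G$-structures goes back to Bryant~\cite{Bryant}. Its analogue for the dual $4$-form $\ps=*\ph$ of a coclosed $\G$-structure, the Laplacian \emph{coflow}, was introduced by Karigiannis--McKay--Tsui~\cite{KMT}. Their main subject was the self-similar solutions of this flow, which are given by the equation
\begin{equation}\label{soliton}
d\ps=0,\qquad \Delta\ps=\lambda\ps+\Lie_X\ps
\end{equation}
for a constant $\lambda$ and a vector field $X$. They proved that a compact solution is either torsion-free or has $\lambda>0$. Their compact examples with $\lambda>0$ are the nearly parallel $\G$-structures and the product of a circle with a nearly K\"ahler $6$-manifold. In all of these, $\ps$ is an eigenform of its Laplacian. Eigenforms play the role that Einstein metrics play among Ricci solitons~\cite{Lin}, and we call them \emph{trivial} solitons.

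\begin{remark}
The coflow is $\partial_t\ps=-\Delta\ps$ in~\cite{KMT}, and $\partial_t\ps=\Delta\ps$ in most papers since Grigorian's~\cite{Grigorian}. Equation~\eqref{soliton} describes the solitons for both signs. Those with $\lambda>0$ shrink for the first sign and expand for the second. Nothing below depends on short-time existence for either flow.
\end{remark}

Non-trivial solitons have since been found on solvable Lie groups by Bagaglini--Fino~\cite{BF}, Moreno--S\'a Earp~\cite{MSE}, Kath--Lauret~\cite{KL} and Moreno--Saavedra~\cite{MS}. These are noncompact. As is pointed out in~\cite{KL} for the examples there, a lattice does not help, because the vector field does not descend to the quotient. On compact $3$-Sasakian manifolds, the coflow solutions of Kennon--Lotay~\cite{KennonLotay} converge after rescaling to nearly parallel structures; see also Lotay--Stein~\cite{LotayStein}. To our knowledge, no compact non-trivial soliton has been found. For the Ricci flow, every compact soliton is gradient and every compact expanding soliton is Einstein~\cite{Perelman}, so one might expect that there are none.

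In this paper we show that they exist. In Theorem~\ref{hypthm} we write one down on the unit tangent bundle of any closed oriented hyperbolic $4$-manifold. It moves by the geodesic flow, which is Anosov, and it is not gradient. The same $\G$-structure is a soliton for $\partial_t\ph=\Delta\ph$, so it also gives a negative answer to the question of Lauret~\cite{Lauret} whether every compact Laplacian soliton is gradient. (It is not closed, and says nothing about the version of this question for closed $\G$-structures in~\cite{LotayWei}.)

Our main result, Theorem~\ref{mainthm}, is that non-trivial solitons exist on infinitely many \emph{simply connected} closed manifolds. These can be compared with the first compact non-Einstein Ricci solitons, due to Koiso~\cite{Koiso} and Cao~\cite{Cao}. The manifolds are the $3$-Sasakian Eschenburg spaces $\cS(p_1,p_2,p_3)$ of Boyer--Galicki--Mann~\cite{BGMann} whose weights have ratios close to $1$. The proof rests on the factorization
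\[
\Delta\ps-16\ps=(d*{}+4)(d\ph-4\ps).
\]
The second factor vanishes for nearly parallel structures. We find solitons at places where the \emph{first} factor degenerates and the second does not vanish. The source of the degeneracy is the space of infinitesimal deformations of the Aloff--Wallach space $\cS(1,1,1)$. This space was found by Alexandrov--Semmelmann~\cite{AS}, and was shown to be obstructed by Dwivedi--Singhal~\cite{DS} and Nagy--Semmelmann~\cite{NS}.

Finally, Theorem~\ref{spherethm} shows that trivial solitons are also far more plentiful than the earlier examples suggest. Every homotopy $7$-sphere, including $S^7$, carries uncountably many that are not nearly parallel.

Section~\ref{reviewsec} recalls what we need about coclosed $\G$-structures. Sections~\ref{hypsec} and~\ref{sasakisec} treat unit tangent bundles and homotopy spheres, and are independent of the rest. Section~\ref{eschsec} sets up the Eschenburg spaces with real weights and contains the explicit computations. In Section~\ref{solsec} we solve the soliton equation on them.

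\emph{Note:} All manifolds are connected, and $\Delta=dd^*+d^*d$ is the non-negative Hodge Laplacian. We write $\langle\cdot,\cdot\rangle$ for pointwise inner products and $\llangle\cdot,\cdot\rrangle$ for $L^2$ inner products.

\section{Review of coclosed $\G$-structures and their solitons}\label{reviewsec}

We follow the conventions of~\cite{Bryant}. In a suitable oriented orthonormal coframe,
\begin{equation}\label{phi}
\ph=e^{123}+e^{145}+e^{167}+e^{246}-e^{257}-e^{347}-e^{356}.
\end{equation}
We write $\pi_1,\pi_7,\pi_{27}$ for the projections of $\Lambda^4=\Lambda^4_1\oplus\Lambda^4_7\oplus\Lambda^4_{27}$. We identify $\Lambda^4_7$ with the tangent bundle by $X\mapsto X^\flat\wedge\ph$. Since $*(X^\flat\wedge\ph)=-X\hook\ps$, every $4$-form $\chi$ satisfies
\begin{equation}\label{pair7}
(X\hook\ps)\wedge\chi=-4\langle X,\pi_7\chi\rangle\,\vol.
\end{equation}
Once the orientation is fixed, $\ps$ determines $\ph$, and the derivative of $\ps\mapsto\ph$ is
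\begin{equation}\label{J}
J\chi=*\left(\tfrac34\pi_1+\pi_7-\pi_{27}\right)\chi .
\end{equation}
An endomorphism $k$ of the cotangent bundle extends to a derivation $k\diamond{}$ of the exterior algebra. If $k$ is symmetric and trace-free, then $k\diamond\ph\in\Lambda^3_{27}$, the operators $*$ and $k\diamond{}$ anticommute, and the variation $k\diamond\ps$ of $\ps$ changes the metric by $2k$.

If $d\ps=0$, then $d\ph=\tau_0\ps+*\tau_3$ with $\tau_3\in\Omega^3_{27}$. In particular
\begin{equation}\label{bianchi}
\pi_7\,d\ph=0,\qquad \Delta\ps=d*d\ph .
\end{equation}
The structure is \emph{nearly parallel} if $d\ph$ is a nonzero constant multiple of $\ps$.

\begin{definition}
A \emph{soliton} is a $\G$-structure satisfying~\eqref{soliton} for some $\lambda$ and $X$. It is \emph{gradient} if $X$ can be chosen to be a gradient, and \emph{trivial} if $X$ can be chosen to be zero.
\end{definition}

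\begin{remark}\label{uniquermk}
A homothetic vector field on a closed manifold is Killing. Hence on a closed manifold $\lambda$ is determined by $\ps$, and $X$ is determined up to a Killing field that preserves $\ps$. In particular, the soliton is trivial if and only if $\Lie_X\ps=0$.
\end{remark}

\begin{lemma}\label{constlemma}
For a trivial soliton, $\tau_0$ and $|\tau_3|$ are constant.
\end{lemma}
\begin{proof}
For any coclosed structure, the $\Lambda^4_7$ component of $\Delta\ps$ is a nonzero constant multiple of $d\tau_0\wedge\ph$; see~\cite[Section 4]{GrigorianSurvey}. So $\tau_0$ is constant. Differentiating $\ph\wedge*d\ph=0$ gives $\ph\wedge\Delta\ps=|d\ph|^2\vol$, and thus $7\tau_0^2+|\tau_3|^2=7\lambda$.
\end{proof}

\section{The case of a unit tangent bundle}\label{hypsec}

Let $N^4$ be an oriented manifold of constant curvature $-1$. Let $M^7$ be its unit tangent bundle and $\xi$ the generator of the geodesic flow. On the oriented orthonormal frame bundle of $N$, which is an $\mathrm{SO}(3)$-bundle over $M$, we have the tautological forms $\theta^0,\dots,\theta^3$ and the connection forms $\omega^a_b$. For $i=1,2,3$, put
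\[
\theta=\theta^0,\qquad u^i=\tfrac1{\sqrt2}(\theta^i+\omega^i_0),\qquad s^i=\tfrac1{\sqrt2}(\theta^i-\omega^i_0).
\]
Cartan's structure equations give
\begin{equation}\label{hypstructure}
d\theta=\sum_i u^i\wedge s^i,\qquad du^i=\theta\wedge u^i-\sum_j\omega^i_j\wedge u^j,\qquad ds^i=-\theta\wedge s^i-\sum_j\omega^i_j\wedge s^j .
\end{equation}
Define $3$-forms $\alpha_0,\dots,\alpha_3$ by
\[
(u^1+zs^1)\wedge(u^2+zs^2)\wedge(u^3+zs^3)=\alpha_0+z\alpha_1+z^2\alpha_2+z^3\alpha_3 .
\]
They are $\mathrm{SO}(3)$-invariant, so they descend to $M$, as does $\theta$. We have $\theta(\xi)=1$ and $\xi\hook\alpha_n=\xi\hook d\theta=0$, and~\eqref{hypstructure} gives
\begin{equation}\label{dalpha}
d\alpha_n=(3-2n)\,\theta\wedge\alpha_n,\qquad d\theta\wedge\alpha_n=0 .
\end{equation}
For a constant $r>0$, set $\omega=r^2d\theta$ and
\begin{equation}\label{hypforms}
\ph=\theta\wedge\omega+r^3(\alpha_0-\alpha_2),\qquad \ps=\tfrac12\omega^2-r^3\,\theta\wedge(\alpha_1-\alpha_3).
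\end{equation}
This is the $\G$-structure~\eqref{phi} for the coframe $(\theta,ru^1,rs^1,ru^2,rs^2,ru^3,rs^3)$. Structures of this kind on unit tangent bundles were introduced by Albuquerque--Salavessa~\cite{AlbSal} and studied further in~\cite{Alb}.

\begin{theorem}\label{hypthm}
For $r^4=\frac43$, the $\G$-structure~\eqref{hypforms} is coclosed and satisfies
\[
\Delta\ps=3\ps-2\Lie_\xi\ps,\qquad \Delta\ph=3\ph+2\Lie_\xi\ph,
\]
with $\Lie_\xi\ps\neq0$ and $\Lie_\xi\ph\neq0$. If $N$ is closed, it is a compact non-trivial soliton, and in neither equation can the vector field be replaced by a gradient.
\end{theorem}
\begin{proof}
By~\eqref{dalpha} we have $d\ps=0$ and $d\ph=r^{-2}\omega^2+r^3\,\theta\wedge(3\alpha_0+\alpha_2)$. The Hodge star sends $\frac12\omega^2$ to $\theta\wedge\omega$, and sends $\theta\wedge\alpha_0,\ \theta\wedge\alpha_1,\ \theta\wedge\alpha_2,\ \theta\wedge\alpha_3$ to $-\alpha_3,\ \alpha_2,\ -\alpha_1,\ \alpha_0$, respectively. Therefore
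\[
*d\ph=2r^{-2}\,\theta\wedge\omega-r^3(\alpha_1+3\alpha_3),\qquad \Delta\ps=2r^{-4}\omega^2+r^3\,\theta\wedge(9\alpha_3-\alpha_1).
\]
When $r^4=\frac43$, this gives
\[
\Delta\ps-3\ps=2r^3\,\theta\wedge(\alpha_1+3\alpha_3),\qquad \Delta\ph-3\ph=*(\Delta\ps-3\ps)=2r^3(3\alpha_0+\alpha_2).
\]
On the other hand, $\Lie_\xi\theta=0$ and $\Lie_\xi\alpha_n=(3-2n)\alpha_n$. So $\Lie_\xi\ps=-r^3\,\theta\wedge(\alpha_1+3\alpha_3)$ and $\Lie_\xi\ph=r^3(3\alpha_0+\alpha_2)$, which proves both equations.

Suppose that $N$ is closed and that one of the equations also holds with a vector field $\nabla f$, possibly with another constant. As in Remark~\ref{uniquermk}, the field $\nabla f\pm2\xi$ is Killing and preserves the $\G$-structure. The volume form is a constant multiple of $\theta\wedge(d\theta)^3$, so $\xi$ is divergence-free. Thus $f$ is harmonic, hence constant, and $\xi$ preserves the $\G$-structure. This is a contradiction.
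\end{proof}

If $\Phi_s$ denotes the geodesic flow, the corresponding solution of $\partial_t\ps=\Delta\ps$ is $(1+\frac32t)^2\,\Phi_{s(t)}^*\ps$, where $s(t)=-\frac43\log(1+\frac32t)$.

\section{The case of a negative Sasakian manifold}\label{sasakisec}

Let $M^7$ be Sasakian, with contact form $\eta$, transverse K\"ahler form $\omega=\frac12d\eta$ and transverse metric $g^T$. The Sasaki--Einstein condition is $\mathrm{Ric}^T=8g^T$, and it leads to nearly parallel structures~\cite{FKMS}. The coflow in the case $\mathrm{Ric}^T=0$ was studied by Lotay--S\'a Earp--Saavedra~\cite{LSS}. Here we consider the negative case.

\begin{proposition}\label{sasakiprop}
A simply connected Sasakian $7$-manifold with $\mathrm{Ric}^T=-8g^T$ carries a coclosed $\G$-structure with $\Delta\ps=16\ps$ that is not nearly parallel. It induces the Sasakian metric, and $\ph+\frac14*d\ph=2\eta\wedge\omega$.
\end{proposition}
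\begin{proof}
The transverse Levi-Civita connection $\nabla$ on the bundle of transverse $(3,0)$-forms has curvature $-8i\omega=-4i\,d\eta$. So $\nabla+4i\eta$ is flat and unitary. It has a parallel section $\Omega$, which we normalize so that $(\omega,\Omega)$ is a transverse $\mathrm{SU}(3)$-structure. Then $d\Omega=-4i\eta\wedge\Omega$. The $\G$-structure
\[
\ph=\eta\wedge\omega+\Re\Omega,\qquad \ps=\tfrac12\omega^2-\eta\wedge\Im\Omega
\]
is coclosed, and $d\ph=2\omega^2+4\eta\wedge\Im\Omega$. Hence $*d\ph=4(\eta\wedge\omega-\Re\Omega)$ and $d*d\ph=16\ps$.
\end{proof}

\begin{theorem}\label{spherethm}
Each of the $28$ oriented homotopy $7$-spheres carries a continuum of pairwise non-homothetic trivial solitons, none of which is nearly parallel.
\end{theorem}
\begin{proof}
Let $n\geq1$ and $m=20n+1$, and let $\Phi(z_0,z_1,z_2)$ define a smooth plane quartic curve. Consider the link $L\subset S^9$ of the singularity
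\[
\Phi(z_0,z_1,z_2)+z_3^5+z_4^m=0 .
\]
It has weights $(5m,5m,5m,4m,20)$ and degree $20m$. The degree exceeds the sum of the weights, so the standard Sasakian structure on $L$ is negative. By the transverse Aubin--Yau theorem~\cite{ElKacimi,BGMatzeu}, after rescaling the Reeb field it can be deformed to satisfy $\mathrm{Ric}^T=-8g^T$, keeping the Reeb field and the transverse complex structure. The link is simply connected, so Proposition~\ref{sasakiprop} applies.

The smooth quartics form a connected family, so to find the diffeomorphism type we may take $\Phi=z_0^4+z_1^4+z_2^4$. We use the results of Brieskorn~\cite{Brieskorn} for the exponents $(a_i)=(4,4,4,5,m)$. Two of them are coprime to all the others, so $L$ is a homotopy sphere. Its class in $\Theta_7\cong\Z/28$ is $\sigma/8$, where $\sigma$ is the sum of $(-1)^{\lfloor\sum x_i/a_i\rfloor}$ over all integers $0<x_i<a_i$. Put $\ell=x_0+x_1+x_2$ and $K=5\ell+4x_3$, and let $\bar K\in\{1,\dots,19\}$ be the residue of $K$ modulo $20$. The sum over $x_4$ equals $n(-1)^{\lfloor K/20\rfloor}(20-2\bar K)$. The values $\ell=3,\dots,9$ have multiplicities $1,3,6,7,6,3,1$, and summing over $x_3$ gives $n$ times $-36,0,36,48,36,0,-36$, respectively. Hence $\sigma/8=87n$. Since $87$ is coprime to $28$, every class occurs.

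A homothety between two of these solitons is an isometry, because $\lambda=16$ for both. By Proposition~\ref{sasakiprop} it preserves $\eta\wedge\omega$ up to sign. It therefore preserves the Reeb field and the transverse complex structure up to sign. The largest isotropy group of the Reeb action has order $5m$, and it occurs exactly where $z_3=z_4=0$. The orbit space of this set is the curve $\{\Phi=0\}$. So the soliton determines $n$, and it determines the quartic curve up to isomorphism and conjugation. There is a continuum of such curves.
\end{proof}

\section{Eschenburg spaces and their associated $\G$-structures}\label{eschsec}

Let $p=(p_1,p_2,p_3)$ have positive entries. On $S^{11}\subset\mathbb H^3$, consider the vector field $Z_p=(ip_1u_1,ip_2u_2,ip_3u_3)$ and the submanifold
\[
N_p=\{u\in S^{11}:\mu_p(u)=0\},\qquad \mu_p(u)=\sum_a p_a\bar u_a i u_a .
\]
We recall the following from~\cite{BGMann}. The three contact forms of $S^{11}$, defined by the right action of $\mathrm{Sp}(1)$, restrict to forms on $N_p$ that are basic for $Z_p$. They induce a $3$-Sasakian structure on the local leaf spaces of $Z_p$. This local statement holds for real weights, and it depends only on the ray through $p$. If the $p_a$ are pairwise coprime integers, the leaf space is a closed simply connected $7$-manifold $\cS(p)$, and $H^4(\cS(p);\Z)$ is cyclic of order $p_1p_2+p_2p_3+p_3p_1$. We put $M=\cS(1,1,1)$. It is the Aloff--Wallach space $\mathrm{SU}(3)/\mathrm U(1)$, a principal $\mathrm{SO}(3)$-bundle over $\C P^2$.

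Every $3$-Sasakian $7$-manifold has a \emph{squashed} nearly parallel $\G$-structure~\cite{FKMS,GS}. We normalize it so that $d\ph=4\ps$, which multiplies the horizontal metric by $\frac95$. Then
\begin{equation}\label{squashed}
\begin{gathered}
\ph=e^{123}+\sum e^i\wedge\omega_i,\qquad \ps=\vol_H+\sum e^{jk}\wedge\omega_i,\\
de^i=-\tfrac{10}3e^{jk}+\tfrac23\omega_i,\qquad d\omega_i=-\tfrac{10}3(e^j\wedge\omega_k-e^k\wedge\omega_j).
\end{gathered}
\end{equation}
Here $(i,j,k)$ is a cyclic permutation of $(1,2,3)$, the $e^i$ are constant multiples of the contact forms, and the $\omega_i$ are horizontal self-dual $2$-forms, given by~\eqref{phi} in a suitable coframe. The local $4$-dimensional base is Einstein with constant $\frac{20}3$.

\subsection{Real weights}\label{weightsec}

From now on $t$ is not a time variable. It is a small element of $\mathfrak t=\{t\in\R^3:t_1+t_2+t_3=0\}$, and $p=(1,1,1)+t$. We transfer all the equations to the fixed manifold $M$, using a form of Swann's twist construction~\cite{Swann}.

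Let $G$ be the compact group generated by $\mathrm{Sp}(1)$, by the diagonal torus $T^3$ acting on the left, and by left multiplication by the quaternion $j$. It preserves $N_p$ and the contact forms. The element $j$ reverses the generators of $T^3$. The map $u_a\mapsto\sqrt{p_a}\,u_a$, followed by normalization, is a $G$-equivariant diffeomorphism from $N_p$ to $V=N_{(1,1,1)}$, and it preserves $Z_p$. \emph{From now on all functions, forms and vector fields on $V$ and $M$ are $G$-invariant, unless we say otherwise.}

Let $\theta$ be the connection form of the circle bundle $V\to M$ given by the round metric. For small $t$ the function $\theta(Z_p)$ is positive, so $\ker\theta$ is transverse to $Z_p$. Restriction to $\ker\theta$ identifies the $Z_p$-basic forms on $V$ with the forms on $M$, and similarly for transverse vector fields. If $K_t$ is the projection of $Z_p$ to $M$, then the basic form corresponding to $\beta$ is $\beta-\theta(Z_p)^{-1}\theta\wedge(K_t\hook\beta)$. So the exterior derivative of basic forms becomes
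\begin{equation}\label{dt}
d_t\beta=d\beta-\theta(Z_p)^{-1}\,d\theta\wedge(K_t\hook\beta).
\end{equation}
This differs from $d=d_0$ by a term of order zero that is smooth in $t$. Every local identity of $\G$-geometry holds with $d_t$ in place of $d$, since it holds on the local leaf spaces. Moreover, the integral
\[
\int_t\beta=\int_M\theta(Z_p)^{-1}\beta
\]
vanishes on $d_t$-exact $7$-forms. Indeed, up to a constant it is $\int_V\theta_t\wedge\beta$ with $\theta_t=\theta/\theta(Z_p)$, and $d\theta_t$ is basic, while a basic $8$-form is zero.

The squashed structures now form a smooth family $\ps_t$ of $\G$-structures on $M$ with $d_t\ph_t=4\ps_t$. If $p$ is proportional to a triple of pairwise coprime integers, any solution on $M$ of the soliton equation for $d_t$ is a soliton on the corresponding Eschenburg space.

Fix a H\"older exponent in $(0,1)$, and write $C^\ell$ for the corresponding H\"older space with $\ell$ derivatives. Let $\cX^\ell$ be the vector fields and $\cZ^\ell_t$ the $d_t$-closed $4$-forms of class $C^\ell$. Let $d_t^*$ be the adjoint of $d_t$ for the metric of $\ps_0$. Since $b_4(M)=0$, the elliptic operator $d_td_t^*+d_t^*d_t$ is invertible on $4$-forms for small $t$. So every element of $\cZ^\ell_t$ is $d_t$-exact, and
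\[
P_t=d_td_t^*(d_td_t^*+d_t^*d_t)^{-1}
\]
is a bounded projection onto $\cZ_t^\ell$ that is smooth in $t$. For $\ell=1,2$ and small $t$, it restricts to an isomorphism $\cZ^\ell_0\to\cZ^\ell_t$. We use these isomorphisms whenever we speak of smooth dependence on $t$.

The symmetric group $S_3$ acts on $V$, $M$ and $\mathfrak t$ by permuting coordinates, and all of these constructions are equivariant.

\begin{lemma}\label{nondeglemma}
On $(M,\ps_0)$, none of $7$, $8$, $16$ is an eigenvalue of $\Delta$ on invariant functions, and there is no nonzero invariant Killing field.
\end{lemma}
\begin{proof}
The fibres of $M\to\C P^2$ are totally geodesic, and the eigenvalues of $\C P^2$ with Einstein constant $\frac{20}3$ are $0,\frac{40}3,\frac{320}9,\dots$. An invariant Killing field projects to a Killing field of $\C P^2$ that commutes with the maximal torus. The projection therefore lies in the Lie algebra of that torus, and it vanishes because $j$ reverses it. So the field is vertical, and it is an infinitesimal gauge transformation preserving the connection. By~\eqref{squashed} the curvature spans $\mathfrak{so}(3)$, so the field is zero.
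\end{proof}

\subsection{Some eigenforms of $*d$}

The next lemma is local, and applies to each $\ps_t$. These forms also appear in~\cite{NS}. Let $f$ be a function on the base with $\Delta f=\nu f$, and let $h$ be its trace-free Hessian on the base. Put
\begin{gather*}
\beta_1=fe^{123},\qquad \beta_2=f\sum e^i\wedge\omega_i,\qquad \beta_3=\sum e^{jk}\wedge(\nabla f\hook\omega_i),\\
\beta_4=\nabla f\hook\vol_H,\qquad \beta_5=\sum e^i\wedge(h\diamond\omega_i).
\end{gather*}

\begin{lemma}\label{modelemma}
Suppose that $\kappa(\kappa+\frac23)=\nu$ and $\kappa\neq-\frac{10}3$. Then
\[
\zeta_f=\tfrac\kappa2(6\beta_1-\beta_2)+(\beta_3-3\beta_4)-(\kappa+\tfrac{10}3)^{-1}\beta_5
\]
lies in $\Omega^3_{27}$ and satisfies $*d\zeta_f=\kappa\zeta_f$.
\end{lemma}
\begin{proof}
Each of $6\beta_1-\beta_2$, $\beta_3-3\beta_4$ and $\beta_5$ has the form $k\diamond\ph$ with $k$ symmetric and trace-free. For the first, $k$ is $2f$ vertically and $-\frac32f$ horizontally. For the second, $k$ is off-diagonal with $k(e^i)=-\nabla f\hook\omega_i$. For the third, $k=h$.

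We have $(\nabla f\hook\omega_i)\wedge\omega_i=\beta_4$ and $(\nabla f\hook\omega_i)\wedge\omega_j=-(\nabla f\hook\omega_j)\wedge\omega_i=df\wedge\omega_k$. The horizontal part of $d(\nabla f\hook\omega_i)$ is $-\frac\nu2f\omega_i+h\diamond\omega_i$, and $h\diamond\omega_i$ is anti-self-dual. With~\eqref{squashed}, these give
\begin{gather*}
*d\beta_1=\tfrac23\beta_2-\beta_4,\qquad *d\beta_2=4\beta_1+\tfrac{10}3\beta_2-\beta_3,\qquad *d\beta_3=-\tfrac\nu2\beta_2+\tfrac43\beta_3-\beta_5,\\
*d\beta_4=-\nu\beta_1,\qquad d\sum e^i\wedge(\nabla f\hook\omega_i)=\tfrac\nu2\beta_2+\tfrac{10}3\beta_3+2\beta_4-\beta_5 .
\end{gather*}
Applying $*d$ to the last identity yields $*d\beta_5=(\frac{40}9-\frac\nu2)\beta_3-\frac{10}3\beta_5$. The claim follows on comparing coefficients, using $\frac{40}9-\frac\nu2=(\frac43-\frac\kappa2)(\kappa+\frac{10}3)$.
\end{proof}

We always take the negative root $\kappa$. Then $\kappa=-4$ exactly when $\nu=\frac{40}3$, the first eigenvalue of $\C P^2$. By~\cite{AS}, the space of all $\zeta\in\Omega^3_{27}(M,\ps_0)$ with $*d\zeta=-4\zeta$, invariant or not, has dimension $8$. It therefore consists of the forms $\zeta_f$ with $f$ a first eigenfunction; this is also~\cite[Theorem 1.1]{NS}. Taking invariant elements and Hodge duals, we obtain
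\begin{equation}\label{E}
\cE:=\{v\in\Omega^4_{27}:d*v=-4v\}=\Big\{*\zeta_f:\ f=\sum c_a|z_a|^2,\ \sum c_a=0\Big\},
\end{equation}
where $z$ are homogeneous coordinates with $|z|=1$. As representations of $S_3$, both $\cE$ and $\mathfrak t$ are the standard $2$-dimensional one.

\begin{lemma}\label{cubiclemma}
\emph{(i)} No nonzero element of $\cE$ has constant pointwise norm.

\emph{(ii)} Let $f=\frac13-|z_3|^2$, and write $\zeta_f=k\diamond\ph$ with $k$ symmetric. Then $\llangle k\diamond\zeta_f,\zeta_f\rrangle\neq0$.
\end{lemma}
Part (ii) is the second order obstruction of~\cite{DS,NS}. We include a proof in the form that we need.
\begin{proof}
Here $\zeta_f=-12\beta_1+2\beta_2+\beta_3-3\beta_4+\frac32\beta_5$. The holomorphic sectional curvature of $\C P^2$ is $4\varrho$, where $\varrho=\frac{10}9$.

(i) At the $a$-th coordinate point we have $f=c_a$ and $df=0$, and $h$ has double eigenvalues $\pm\varrho(c_b-c_{b'})$, where $\{a,b,b'\}=\{1,2,3\}$. Over this point,
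\[
|\zeta_f|^2=168f^2+\tfrac92|h|^2=168c_a^2+18\varrho^2(c_b-c_{b'})^2=\tfrac{304}3c_a^2+\tfrac{400}9|c|^2 .
\]
If the norm is constant, then $c_1^2=c_2^2=c_3^2$. Since $\sum c_a=0$, this forces $c=0$.

(ii) Put $y=1-|z_3|^2$, so that $f=y-\frac23$. In a suitable adapted coframe, $df=se^4$ and $h=\mathrm{diag}(u,u,-u,-u)$, where $s^2=4\varrho y(1-y)$ and $u=-\varrho y$. Then
\begin{align*}
\zeta_f={}&-12fe^{123}+(2f+3u)e^{145}+(2f-3u)e^{167}+2f(e^{246}-e^{257}-e^{347}-e^{356})\\
&+s(e^{235}-e^{136}-e^{127}-3e^{567}).
\end{align*}
The diagonal entries of $k$ are $-4f$ three times, $3f+\frac32u$ twice, and $3f-\frac32u$ twice. The other nonzero entries are $k_{15}=k_{26}=-k_{37}=-s$ and their transposes. The diagonal part contributes $-1680f^3+108fu^2+(66f-15u)s^2$ to $\langle k\diamond\zeta_f,\zeta_f\rangle$, and the rest contributes $2(66f-15u)s^2$. Thus
\[
\langle k\diamond\zeta_f,\zeta_f\rangle=-1680f^3+108fu^2+198fs^2-45us^2 .
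\]
The function $y$ has distribution $2y\,dy$ on $[0,1]$. The averages of $f^3$, $fu^2$, $fs^2$ and $us^2$ are therefore $-\frac1{135}$, $\frac1{15}\varrho^2$, $-\frac2{45}\varrho$ and $-\frac25\varrho^2$. So the average of $\langle k\diamond\zeta_f,\zeta_f\rangle$ is $\frac{304}9$.
\end{proof}

\subsection{The first eigenvalue}

Suppose that $p$ is proportional to $(1,1,q)$, so that there is an additional $\mathrm U(2)$ symmetry. For $q=1$, the eigenvalue $\frac{40}3$ is simple among the $\mathrm U(2)$-invariant functions. It therefore extends to a smooth family of eigenvalues $\nu(q)$, with a smooth family of eigenfunctions.

\begin{lemma}\label{crosslemma}
We have $\nu'(1)=\frac{32}9$.
\end{lemma}
\begin{proof}
We take $p=(1,1,q)$ and work with the $3$-Sasakian metric, for which the eigenvalue is $\frac95\nu$. Put $x=|u_3|^2$ and $n=|Z_p|^2=1+(q^2-1)x$. The normal space of $N_p$ in $S^{11}$ is spanned by the orthogonal vectors $Z_pi,Z_pj,Z_pk$. So on $N_p$,
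\[
|\nabla x|^2=4x(1-x)-\frac{4q^2x^2}n=\frac{4x\big((1-x)^2-q^2x^2\big)}n .
\]
The transverse volume is $\vol_{N_p}/|Z_p|$. By the coarea formula, it is a constant multiple of $n\,\delta(\mu_p)\vol_{S^{11}}$, where $\delta$ is the Dirac measure on $\R^3$.

On $S^{11}$, the distribution of $x$ is proportional to $x(1-x)^3dx$. For given $x$, we have $\mu_p=(1-x)w+qxw'$. Here $w$ and $w'$ are independent, $|w'|=1$, and $w$ is the image of a random point of $S^7$ under $(u_1,u_2)\mapsto\bar u_1iu_1+\bar u_2iu_2$. The vector $w$ is uniformly distributed in the unit ball. Indeed, $y=|u_1|^2$ has density $6y(1-y)$ on $S^7$, and for given $y$ the length $r=|w|$ has density $r/(2y(1-y))$ on $|2y-1|\leq r\leq1$; so $r$ has density $3r^2$. It follows that the conditional density of $\mu_p$ at $0$ is a constant multiple of $(1-x)^{-3}$ if $qx<1-x$, and is zero if $qx>1-x$. The transverse volume thus pushes forward to a multiple of $xn\,dx$ on $[0,\frac1{1+q}]$.

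For $q=1$, the Laplacian on functions of $x$ is therefore $f\mapsto-x^{-1}(4x^2(1-2x)f')'$, and $x-\frac13$ is an eigenfunction with eigenvalue $24$. An eigenfunction is a critical point of the Rayleigh quotient. So $\frac95\nu'(1)$ is the derivative at $q=1$ of $I_1/I_0$, where
\[
I_1=\int_0^{1/(1+q)}4x^2\big((1-x)^2-q^2x^2\big)\,dx,\qquad I_0=\int_0^{1/(1+q)}xn\,(x-\tfrac13)^2\,dx .
\]
At $q=1$ we find $I_1=\frac1{24}$, $I_1'=-\frac1{20}$, $I_0=\frac1{576}$ and $I_0'=\frac1{1080}-\frac1{288}=-\frac{11}{4320}$. Hence $(I_1/I_0)'=\frac{32}5$.
\end{proof}

\section{The soliton equation on Eschenburg spaces}\label{solsec}

We can now state the main result.

\begin{theorem}\label{mainthm}
There is an $\varepsilon>0$ with the following property. Let $p_1,p_2,p_3$ be pairwise coprime positive integers with $1<\max p_a/\min p_a<1+\varepsilon$. Then $\cS(p)$ carries a smooth non-trivial soliton of the Laplacian coflow, and its metric has positive Ricci curvature.

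In particular, closed simply connected $7$-manifolds of infinitely many homotopy types carry non-trivial solitons.
\end{theorem}

For the last statement, take $p=(2n-1,2n,2n+1)$ with $n$ large, so that $H^4(\cS(p);\Z)$ has order $12n^2-1$. The rest of the section proves the first statement. For a $d_t$-closed $\G$-structure $\ps$, put $E_t(\ps)=d_t\ph-4\ps$. By~\eqref{bianchi},
\begin{equation}\label{factor}
\pi_7E_t(\ps)=0,\qquad \Delta\ps-16\ps=(d_t*{}+4)E_t(\ps),
\end{equation}
where $*$, $\pi_7$ and $\Delta=d_t*d_t*{}$ are those of $\ps$. Thus it is enough to find $\ps$, a $d_t$-closed $4$-form $\gamma$ and a vector field $X$ with
\begin{equation}\label{system}
E_t(\ps)=\gamma,\qquad (d_t*{}+4)\gamma=d_t(X\hook\ps).
\end{equation}

\subsection{The linearized equations}

In this subsection we work at $(\ps_0,0)$ and drop the subscript $0$. On closed $4$-forms we have the operator $D=d*{}$, which is self-adjoint with $D^2=\Delta$, and the linearization $L=dJ-4$ of $E$. Put
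\[
A(f)=d(f\ph)=df\wedge\ph+4f\ps,\qquad B(X)=\Lie_X\ps=d(X\hook\ps),\qquad C(X)=X+\tfrac12\curl X,
\]
where $(\curl X)^\flat=*(dX^\flat\wedge\ps)$. Since $\nabla_X\ps=-X^\flat\wedge\ph$, we have
\begin{equation}\label{piB}
\pi_1B(X)=\tfrac47(\Div X)\ps,\qquad \pi_7B(X)=-C(X).
\end{equation}
Diffeomorphism invariance gives $LB(X)=0$. Combining this with~\eqref{J} and~\eqref{piB}, and computing directly for $A(f)$, we obtain
\begin{equation}\label{DL}
\begin{aligned}
(D+4)A(f)&=8A(f)-B(\nabla f),&\qquad LA(f)&=-A(f)-B(\nabla f),\\
(D+4)B(X)&=A(\Div X)+2B(C(X)),&\qquad LB(X)&=0 .
\end{aligned}
\end{equation}
Let $\cT^\ell\subset\cZ^\ell$ consist of the closed sections of $\Lambda^4_{27}$. On these, $L=-(D+4)$. Linearizing~\eqref{factor} shows that $\pi_7L=0$ on closed forms. For $\sigma\in\cT^{\ell+1}$ we also have $\ph\wedge D\sigma=d\ph\wedge*\sigma-d(\ph\wedge*\sigma)=0$. Hence $D\cT^{\ell+1}\subset\cT^\ell$.

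By Stokes' theorem and~\eqref{pair7},
\begin{equation}\label{Bpair}
\llangle B(X),\chi\rrangle=-4\llangle X,\pi_7D\chi\rrangle .
\end{equation}
In particular $B^*\cE=0$, where $B^*$ is the formal adjoint of $B$. We write $\Pi$ for the $L^2$-orthogonal projection onto $\cE$.

\begin{lemma}\label{splitlemma}
Let $\ell\geq1$.

\emph{(i)} $C$ is the identity on gradients. It is an isomorphism from the divergence-free fields in $\cX^{\ell+1}$ to those in $\cX^\ell$.

\emph{(ii)} The map $(f,X,\sigma)\mapsto A(f)+B(X)+\sigma$ is an isomorphism $C^{\ell+1}\times\cX^{\ell+1}\times\cT^\ell\to\cZ^\ell$.

\emph{(iii)} The map $D+4:\cT^{\ell+1}\to\cT^\ell$ has kernel $\cE$ and image $\cT^\ell\cap\cE^\perp$.
\end{lemma}
\begin{proof}
(i) The curl is self-adjoint, kills gradients, and has divergence-free image. The self-adjoint operator $(X,f)\mapsto(C(X)+\nabla f,-\Div X)$ is elliptic, so it suffices to show that $C$ is injective on divergence-free fields. If $C(W)=0$ and $\Div W=0$, then $DB(W)=-4B(W)$ by~\eqref{DL}, and $\pi_7B(W)=0$. So~\eqref{Bpair} gives $B(W)=0$, and $W=0$ by Lemma~\ref{nondeglemma}.

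(ii) Given $\chi\in\cZ^\ell$, write $\pi_1\chi=4w\ps$ and $\pi_7\chi=\nabla v+W'$ with $\Div W'=0$. Also write $X=\nabla u+W$ with $\Div W=0$. By~\eqref{piB}, the form $\chi-A(f)-B(X)$ lies in $\cT^\ell$ exactly when
\[
C(W)=-W',\qquad f=u+v,\qquad (7-\Delta)u=7(w-v).
\]
Here we have used the free additive constant in $u$ to make $f-u-v$ vanish. By (i) and Lemma~\ref{nondeglemma}, these equations have a unique solution, with $u\in C^{\ell+2}$, $f\in C^{\ell+1}$ and $W\in\cX^{\ell+1}$.

(iii) Suppose that $D+4$ kills $A(f)+B(\nabla u+W)$. By~\eqref{DL} and (ii), we have $C(W)=0$ and $8f=\Delta u$, and we may normalize $u$ so that $f=2u$. Then $\Delta u=16u$, so $u=f=0$ and $W=0$. Thus the kernel of $D+4$ on $\cZ^{\ell+1}$ is $\cE$. By Hodge theory its image is $\cZ^\ell\cap\cE^\perp$. Since $D+4$ preserves both $\cT$ and the sum of the images of $A$ and $B$, the claim follows.
\end{proof}

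For $v$ of mean zero and $W$ divergence-free, put $R(\nabla v+W)=A(v)-B(C^{-1}W)$. Then $R:\cX^1\to\cZ^1$ is bounded and $\pi_7R$ is the identity.

\begin{proposition}\label{linearprop}
The following maps are isomorphisms:
\begin{align*}
\mathcal A&:\cZ^2\times\cX^2\times\cE\to\cZ^1\times\cX^2\times\cE,&(\gamma,Y,w)&\mapsto\big((D+4)\gamma-B(Y)-w,\ \pi_7\gamma,\ \Pi\gamma\big),\\
\mathcal B&:\cZ^2\times\cX^1\times\cE\to\cZ^1\times\cX^1\times\cE,&(\chi,U,F)&\mapsto\big(L\chi-RU-F,\ B^*\chi,\ \Pi\chi\big).
\end{align*}
\end{proposition}
\begin{proof}
For $\mathcal A$, write $\gamma=A(f)+B(\nabla u+W)+\sigma$ with $\Div W=0$. Write the prescribed first two components as $A(f')+B(X')+\sigma'$ and $\nabla v+W'$, so that $f'\in C^2$, $v\in C^3$ and $X',W'\in\cX^2$. By~\eqref{DL}, the equations are
\begin{gather*}
C(W)=-W',\qquad f=u+v,\qquad (8-\Delta)u=f'-8v,\\
Y=\nabla(2u-f)+2C(W)-X',\qquad (D+4)\sigma-w=\sigma' .
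\end{gather*}
By Lemmas~\ref{nondeglemma} and~\ref{splitlemma}, they determine $W\in\cX^3$, $u\in C^4$, $f\in C^3$, $Y\in\cX^2$ and $w$, and they determine $\sigma\in\cT^2$ modulo $\cE$. The third component fixes the remaining ambiguity.

For $\mathcal B$, applying $\pi_7$ to the first equation determines $U$. What remains of its right hand side lies in the kernel of $\pi_7$. By the proof of Lemma~\ref{splitlemma}(ii), it has the form $A(f')+B(\nabla f')+\sigma'$ with $f'\in C^3$. Write $\chi=A(f)+B(X)+\sigma$. Then~\eqref{DL} gives $f=-f'$ and $(D+4)\sigma+F=-\sigma'$, which determines $F$, and determines $\sigma$ modulo $\cE$. The operator $B^*B:\cX^3\to\cX^1$ is elliptic and self-adjoint, and it is injective by Lemma~\ref{nondeglemma}. So the second component determines $X$. The third again fixes $\sigma$.
\end{proof}

\subsection{Reduction to finite dimensions}

We keep $\Pi$, $B^*$ and $R$ as fixed operators, defined by $\ps_0$. We first solve the second equation of~\eqref{system} modulo $\cE$. For $t$ small and $\ps\in\cZ^2_t$ close to $\ps_0$, the map
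\[
\mathcal A_{\ps,t}(\gamma,Y,w)=\big((d_t*{}+4)\gamma-d_t(Y\hook\ps)-P_tw,\ \pi_7\gamma,\ \Pi\gamma\big),
\]
with $*$ and $\pi_7$ those of $\ps$, goes from $\cZ^2_t\times\cX^2\times\cE$ to $\cZ^1_t\times\cX^2\times\cE$. It depends smoothly on $(\ps,t)$ and is a small perturbation of $\mathcal A$, so it is invertible. For $v\in\cE$, define $(\Gamma v,\Upsilon v,mv)=\mathcal A_{\ps,t}^{-1}(0,0,v)$. These are linear in $v$, smooth in $(\ps,t)$, and satisfy
\begin{equation}\label{Gamma}
(d_t*{}+4)\Gamma v=d_t(\Upsilon v\hook\ps)+P_t\,mv,\qquad \pi_7\Gamma v=0 .
\end{equation}
At $(\ps_0,0)$ we have $\Gamma v=v$, $\Upsilon=0$ and $m=0$.

Next, for small $(a,t)\in\cE\times\mathfrak t$, we solve
\begin{equation}\label{reduced}
E_t(\ps)=P_tRU+\Gamma F,\qquad B^*(\ps-\ps_t)=0,\qquad \Pi(\ps-\ps_t)=a
\end{equation}
for $(\ps,U,F)\in\cZ^2_t\times\cX^1\times\cE$, where $\Gamma$ is evaluated at $(\ps,t)$. The linearization at $(\ps_0,0,0)$ is $\mathcal B$. By the implicit function theorem there is a unique nearby solution, and it is smooth in $(a,t)$. Applying the projection $\pi_7$ of $\ps$ to the first equation gives $\pi_7P_tRU=0$, by~\eqref{factor} and~\eqref{Gamma}. The operator $\pi_7P_tR$ is close to the identity of $\cX^1$, so $U=0$.

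We now regard $\ps$, $F$, $\Gamma$, $\Upsilon$ and $m$ as functions of $(a,t)$. By uniqueness they are $S_3$-equivariant, and
\[
\ps(0,t)=\ps_t,\qquad F(0,t)=0 .
\]
Since $\mathcal B(v,0,0)=(0,0,v)$ for $v\in\cE$, the derivative of $\ps$ at the origin in the direction $a=v$ is $v$, and $F$ vanishes to second order there. Comparing~\eqref{Gamma} and~\eqref{reduced} with~\eqref{system}, we have shown the following.

\begin{proposition}\label{reductionprop}
If $m(a,t)F(a,t)=0$, then $\ps(a,t)$ solves~\eqref{system} with $\gamma=\Gamma F$ and $X=\Upsilon F$.
\end{proposition}

The zeros of $F$ give nearly parallel structures, so we want zeros of $mF$ at which $F\neq0$. Identify $\cE$ and $\mathfrak t$ with $\C$, so that $S_3$ is generated by multiplication by $e^{2\pi i/3}$ and by conjugation, and conjugation is the transposition $(12)$. We arrange that the $L^2$ inner product on $\cE$ is the standard one. Put $\rho=|a|+|t|$.

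\begin{lemma}\label{expansionlemma}
There are nonzero real numbers $m_1,m_2$ such that
\[
m(a,t)v=\overline{(m_1a+m_2t)\,v}+O(\rho^2|v|),\qquad F(a,t)=-\overline{\left(\tfrac12m_1a^2+m_2ta\right)}+O(\rho^3).
\]
\end{lemma}
\begin{proof}
Every $S_3$-equivariant real linear map $\C\to\mathrm{End}_\R(\C)$ is a real multiple of $z\mapsto(v\mapsto\overline{zv})$. This gives the first formula for some $m_1,m_2\in\R$.

To see that $m_1\neq0$, let $v=*\zeta_f$ with $f$ and $k$ as in Lemma~\ref{cubiclemma}(ii). Differentiate~\eqref{Gamma} at the origin in the direction $a=v$, and denote derivatives by dots. We get
\[
(D+4)\dot\Gamma v+d(\dot*\,v)=B(\dot\Upsilon v)+\dot mv .
\]
Take the $L^2$ inner product with $v$. Since $Dv=-4v$ and $B^*v=0$, we obtain
\[
\llangle\dot mv,v\rrangle=\int_Md(\dot*\,v)\wedge*v=-4\int_M\dot*\,v\wedge v .
\]
Now $\dot\ps=v=-k\diamond\ps$, so the metric varies by $-2k$. Therefore $\dot*\,v\wedge v=2\langle k\diamond v,v\rangle\vol=-2\langle k\diamond\zeta_f,\zeta_f\rangle\vol$. By Lemma~\ref{cubiclemma}(ii), $\dot m\neq0$.

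To see that $m_2\neq0$, take $t$ real, so that $p$ is proportional to $(1,1,q)$ with $dq/dt\neq0$. Apply Lemma~\ref{modelemma} to the family of eigenfunctions in Lemma~\ref{crosslemma}, and take Hodge duals. This gives a smooth family $\chi_t\in\cZ^2_t$ of type $27$ for $\ps_t$, with $d_t*\chi_t=\kappa(t)\chi_t$. Here $0\neq\chi_0\in\cE$ and $\kappa(0)=-4$, and $\kappa'(0)\neq0$ because $\nu'(1)\neq0$. Since $\chi_t-P_t\Pi\chi_t=O(t)$, we have
\[
\mathcal A_{\ps_t,t}\big(\chi_t,\,0,\,(\kappa(t)+4)\Pi\chi_t\big)=\big(O(t^2),\,0,\,\Pi\chi_t\big).
\]
The inverses $\mathcal A_{\ps_t,t}^{-1}$ are uniformly bounded, so $m(0,t)\Pi\chi_t=(\kappa(t)+4)\Pi\chi_t+O(t^2)$. Hence $m_2\neq0$.

It remains to expand $F$. Define a bilinear form on $\cZ^1_t$ by $Q_t(d_t\beta,\chi)=\int_t\beta\wedge\chi$. It is well defined and symmetric by Stokes' theorem, and $Q_0=-\frac14\llangle\cdot,\cdot\rrangle$ on $\cE$. Let $v,w\in\cE$ be unit vectors, put $\gamma=\Gamma v$, and let a prime denote the derivative with respect to $a$ in the direction $w$. Differentiate $E_t(\ps)=\Gamma F$ and pair with $\gamma$. Since $F=O(\rho^2)$, this gives
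\[
\int_tJ\ps'\wedge\gamma-4Q_t(\ps',\gamma)=Q_t(\Gamma F',\gamma)+O(\rho^2).
\]
Pairing~\eqref{Gamma} with $\ps'$ gives
\[
\int_t*\gamma\wedge\ps'+4Q_t(\gamma,\ps')=\int_t(\Upsilon v\hook\ps)\wedge\ps'+Q_t(P_tmv,\ps').
\]
The quantities $\pi_1\gamma$, $\pi_1\ps'$, $\pi_7\ps'$ and $\Upsilon$ vanish at the origin, so they are $O(\rho)$. Also $\pi_7\gamma=0$. By~\eqref{J} and~\eqref{pair7}, it follows that $J\ps'\wedge\gamma=-*\gamma\wedge\ps'+O(\rho^2)$ and $(\Upsilon v\hook\ps)\wedge\ps'=O(\rho^2)$. Adding the two identities, we find
\[
Q_t(\Gamma F',\gamma)+Q_t(P_tmv,\ps')=O(\rho^2).
\]
As $F'$ and $m$ are $O(\rho)$, this says that $\llangle F',v\rrangle=-\llangle mv,w\rrangle+O(\rho^2)$. The map $v\mapsto\overline{zv}$ is symmetric, so $F'=-\overline{(m_1a+m_2t)w}+O(\rho^2)$. Integrating from $F(0,t)=0$ gives the second formula.
\end{proof}

\subsection{The solitons}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
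\emph{Existence.} Let $t\neq0$ be small, and put $a=\frac{m_2}{m_1}t(z-1)$ with $z\in\C$ and $|z|\leq\frac12$. By Lemma~\ref{expansionlemma}, uniformly in $z$,
\[
F=\frac{m_2^2}{2m_1}\,\bar t^{\,2}\left(1-\bar z^2+O(|t|)\right),\qquad mF=\frac{m_2^3}{2m_1}\,|t|^2t\left(\bar z(1-z^2)+O(|t|)\right).
\]
On the circle $|z|=\frac12$, the function $\bar z(1-z^2)$ has modulus at least $\frac38$ and winding number $-1$. So for all sufficiently small $t\neq0$, the function $mF$ has a zero in the disc, whereas $F$ has none. By Proposition~\ref{reductionprop}, we obtain a solution $(\ps,\gamma,X)$ of~\eqref{system} in the H\"older space $C^2$, with $\gamma=\Gamma F$ and $F\neq0$. It satisfies $\ps=\ps_0+O(|t|)$ in that space.

\emph{Smoothness.} By~\eqref{dt}, the following are first order differential systems on $M$. The first is quasilinear in $\ps$, and the second is linear in $(\gamma,X)$:
\begin{gather*}
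d_t\ph=4\ps+\gamma,\qquad d_t\ps=0,\qquad B^*(\ps-\ps_t)=0;\\
d_t(*\gamma-X\hook\ps)=-4\gamma,\qquad d_t\gamma=0,\qquad \nabla(\pi_7\gamma)=0 .
\end{gather*}
We claim that both have injective principal symbol. This is an open condition, so it is enough to check it at $\ps_0$. Let $\xi$ be a unit covector, and write $\ph=\xi\wedge\omega+\Re\Omega$ and $\ps=\frac12\omega^2-\xi\wedge\Im\Omega$. Under the stabilizer $\mathrm{SU}(3)$ of $\xi$, we have
\[
\Lambda^3\xi^\perp=\R\Re\Omega\oplus\R\Im\Omega\oplus\Lambda^3_6\oplus\Lambda^3_{12}.
\]
An element of the kernel of the first symbol has the form $\chi=\xi\wedge\beta$ with $\beta\in\Lambda^3\xi^\perp$. It is orthogonal to all the forms $\xi\wedge(Y\hook\ps)$, and these span $\xi\wedge(\R\Im\Omega\oplus\Lambda^3_6)$. So $\beta=c\Re\Omega+\beta_{12}$. Now $\xi\wedge\Re\Omega\in\Lambda^4_7$ and $\xi\wedge\beta_{12}\in\Lambda^4_{27}$. Hence $J\chi$ is the $6$-dimensional Hodge dual of $c\Re\Omega-\beta_{12}$, and the remaining condition $\xi\wedge J\chi=0$ gives $\chi=0$.

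An element $(\gamma,X)$ of the kernel of the second symbol satisfies $\xi\wedge\gamma=0$, $\xi\wedge(*\gamma-X\hook\ps)=0$ and $\pi_7\gamma=0$. The first two conditions give $\gamma\wedge(*\gamma-X\hook\ps)=0$, so $\gamma=0$ by~\eqref{pair7}. Then $\xi\wedge(X\hook\ps)=0$, so $X=0$. This proves the claim.

Suppose now that $\ps,\gamma,X$ lie in the H\"older space $C^\ell$, with $\ell\geq2$. Schauder regularity for the first system gives $\ps\in C^{\ell+1}$, and then the second gives $\gamma,X\in C^{\ell+1}$. By induction the solution is smooth.

\emph{Non-triviality.} If the weights are as in the theorem and $\varepsilon$ is small, they are proportional to $(1,1,1)+t$ for a small $t\neq0$. By Section~\ref{weightsec} and~\eqref{factor}, the solution descends to $\cS(p)$ and satisfies $\Delta\ps=16\ps+\Lie_X\ps$ there. Since $d\ph=4\ps+\Gamma F$, we have $*\tau_3=\pi_{27}\Gamma F$. With $v=F/|F|$, where $|F|$ is the norm in $\cE$, this gives the pointwise estimate
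\[
\frac{|\tau_3|}{|F|}=|v|_{\ps_0}+O(|t|),
\]
uniformly on $M$. By Lemma~\ref{cubiclemma}(i) and compactness of the unit circle in $\cE$, the oscillation of the function $|v|_{\ps_0}$ has a positive lower bound independent of $v$. So $|\tau_3|$ is not constant when $t$ is small. By Lemma~\ref{constlemma}, the soliton is non-trivial.

\emph{Curvature.} The Ricci tensor on the local leaf spaces depends continuously on $t$ and on the $2$-jet of $\ps$. It equals $6g$ at $(\ps_0,0)$, so it is positive for small $t$.
\end{proof}

\begin{remark}
We do not know whether the solitons of Theorem~\ref{mainthm} are gradient. The existence of a compact non-trivial \emph{gradient} soliton is thus left open, and so is the existence of a non-trivial soliton on $S^7$.
\end{remark}

\end{document}
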